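\documentclass[oneside,leqno,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\so{\mathfrak{so}}
\def\gn{\mathfrak{n}}
\def\gh{\mathfrak{h}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cI{\mathcal{I}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\vs{\varsigma}
\def\br{\varsigma_{\rm BR}}
\def\tr{{\rm trace}\,}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}

\title{Sharp Multiplier Thresholds on Two-Step Nilpotent Lie Groups:\\
Generic Values and Diophantine Dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
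We determine the sharp order of smoothness in the Mihlin--H\"ormander theorem
for almost every sub-Laplacian on a two-step nilpotent Lie group, for all
dimensions of the two layers. It is an explicit function of those dimensions
and of the coranks of the Kirillov forms. In particular we obtain its value on
every free two-step group. Then we show that the threshold is not an invariant
of the group, and that no algebraic formula can give it in all cases. On one
group of dimension $70$, a parabolic nilradical with square integrable
representations, we exhibit sub-Laplacians with four coefficients $\theta$ whose
threshold is $\frac{75}{2}+\frac{1}{2(2+\widehat\omega(\theta))}$, where
$\widehat\omega$ is the uniform exponent of Diophantine approximation. These
thresholds fill an interval. So do the critical indices for $L^1$
Bochner--Riesz summability of the Fourier inversion formula.
\end{abstract}

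\section{Introduction}

The Plancherel formula of a two-step nilpotent Lie group $N$ is controlled by the
Kirillov forms $(x,y)\mapsto\lambda([x,y])$, $\lambda\in[\gn,\gn]^*$. When $N$ has
square integrable representations, the Plancherel density is given by
their Pfaffian \cite{MW}. Wolf's stepwise square integrable representations
\cite{W1} give a similar formula for many other groups, among them the free
two-step groups with an odd number of generators \cite{W2}. That is an $L^2$ theory,
and it discards the degenerate forms as a null set.
\medskip

To use the inversion formula in $L^p$ one has to know how it can be summed. The
standard form of the question starts from a homogeneous sub-Laplacian $L$. It
asks for the least order $\vs(L)$ of scale invariant smoothness of $F$ that makes
$F(L)$ of weak type $(1,1)$ and bounded on all $L^p(N)$, $1<p<\infty$. Let $d$ and $Q$ be
the topological and homogeneous dimensions of $N$. Christ \cite{C} and
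Mauceri--Meda \cite{MaMe} proved $\vs(L)\le Q/2$. Hebisch \cite{He} and
M\"uller--Stein \cite{MS} found $\vs(L)=d/2$ on Heisenberg groups. That value has
since been obtained for several other classes, including the two-step groups
with $d\le7$ or $\dim[\gn,\gn]\le2$; see \cite{M,MM1}. For arbitrary two-step
groups Martini and M\"uller \cite{MM2} proved $d/2\le\vs(L)<Q/2$. The problem of
determining $\vs(L)$, even in step two, is recorded as open in \cite{MM3} and \cite{HY}.
\medskip

Here we solve that problem for almost all two-step sub-Laplacians, and we
show that for the rest it involves number theory.
\medskip

A two-step group with layers of dimensions $n$ and $m$, together with a
sub-Laplacian, is given by an $m$--dimensional subspace $\Lambda\subset\so(n)$.
Our first result, Theorem \ref{generic}, says that for all $n\geq 3$ and $m$, and for
all $\Lambda$ outside a proper algebraic subset of the Grassmannian,
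\begin{equation}\label{main1}
\begin{aligned}
2\vs(L)&=\max\Bigl\{n+m,\ \max_k D_k\Bigr\},\quad\text{where}\\
D_k&=\min\Bigl\{2m-\tbinom{k-1}{2},\ \ m+k(n+1-k),\ \
\tbinom n2+k(n+1-k)+1-\tfrac{n-k}{2}\Bigr\}.
\end{aligned}
\end{equation}
Here $k$ runs over the integers $\geq2$ that occur as $\dim\ker\lambda$ with
$0\ne\lambda\in\Lambda$. So the answer is decided by the forms that Plancherel
measure ignores. It equals $d/2$ exactly when $m\le2\lceil n/2\rceil$.
\medskip

The second result concerns the nilradical $N_{n,q}$ of the stabilizer of a
maximal isotropic subspace in $SO(n,n+q)$. Its first layer is a sum of $q$ copies
of $\R^n$, and we write $L_1,\dots,L_q$ for the corresponding partial sub-Laplacians.
Let $L'$ be the sub-Laplacian of $N_{4,1}$. Theorem \ref{arithmetic} says that on the
single group $N_{8,4}\times N_{4,1}$, for every $\theta\in(0,\infty)^4$,
\begin{equation}\label{main2}
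\vs\bigl(\theta_1L_1+\theta_2L_2+\theta_3L_3+\theta_4L_4+L'\bigr)
=\frac{75}{2}+\frac{1}{2(2+\widehat\omega(\theta))}\,.
\end{equation}
Here $\widehat\omega(\theta)\in[3,\infty]$ is the supremum of the $w$ such that, for
all large $X$, some $0\ne p\in\Z^4$ satisfies $|p|\le X$ and
$|p\cdot\theta|\le X^{-w}$. Thus the threshold depends on the sub-Laplacian, is
discontinuous at every $\theta$, and can be transcendental. We do not treat the
endpoint smoothness $s=\vs(L)$, and for a general exceptional $\Lambda$ we obtain
only bounds.
\medskip

Section \ref{heat} reduces the problem to the heat kernel at complex time, and
Section \ref{mehler} continues that kernel analytically in $\lambda$. The groups
$N_{n,q}$ are our model case, and we prove the upper bound for them in Section
\ref{orth}. Section \ref{general} gives an upper bound for every two-step group, and
Section \ref{lower} gives the lower bounds. Formulae (\ref{main1}) and (\ref{main2}) are
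proved in Sections \ref{gen-sec} and \ref{arith-sec}.
\medskip

Several ideas come from earlier work. Cutting the kernel along central
frequencies and applying Cauchy--Schwarz to each piece is the method of \cite{MM1},
and our cutting is in the spirit of \cite{SSS}. Stationary phase applied to Mehler's
formula near $\lambda=0$ gives the bound $d/2$ in \cite{MM2}; we apply it near the
nonzero degenerate forms. The subalgebras $\gh_\lambda$ of Section \ref{lower} are those
that make up the abnormal set in \cite{LMOPV}.

\section{Thresholds and the Heat Kernel}\label{heat}

Let $V=\R^n$, $n\geq3$, and let $\Lambda\subset\so(V)$ have dimension $m\geq1$. Make
$\gn=V+\Lambda^*$ a Lie algebra with $\Lambda^*$ central and
$[x,y](\lambda)=\langle\lambda x,y\rangle$. Let $N$ be the simply connected group, with
exponential coordinates $(x,u)$, and let $L=-\sum X_j^2$ for an orthonormal basis of
$V$. Apart from the $3$--dimensional Heisenberg group, this gives all homogeneous
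sub-Laplacians on two-step stratified groups. Here $d=n+m$ and $Q=n+2m$.
\medskip

Write $L^p_s$ for the Sobolev spaces on $\R$. Fix $0\neq\psi_0\in C_c^\infty(0,\infty)$
and put $\|F\|_{p,s}=\sup_{t\geq0}\|\psi_0F(t\,\cdot)\|_{L^p_s}$. As in \cite{MM2}, let
$\vs_-$, $\vs$ and $\vs_+$ be the infima of the $s$ for which, respectively,
$$
\begin{aligned}
&\|F(L)\|_{L^p\to L^p}\le C_p\|F\|_{\infty,s}&&\text{for all $F$ and all }1<p<\infty,\\
&\|F(L)\|_{L^1\to L^{1,\infty}}\le C\|F\|_{2,s}&&\text{for all }F,\\
&\|F(L)\|_{L^1\to L^1}\le C\|F\|_{L^2_s}&&\text{for all $F$ supported in }[-1,1].
\end{aligned}
$$
By \cite[Theorem 3]{MM2},
\begin{equation}\label{known}
d/2\le\vs_-\le\vs\le\vs_+ .
\end{equation}
Let $\br$ be the infimum of the $\delta>0$ for which $(1-L)_+^\delta$ is bounded on
$L^1(N)$.
\medskip

Throughout, $R$ is a large parameter. The letters $c$ and $C$ denote small and large
positive constants independent of $R$, which may change from one statement to the
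next. We write $\lesssim$ and $\approx$ for estimates up to such constants, and
$\lessapprox$ for estimates up to a factor $C_\epsilon R^\epsilon$ for every $\epsilon>0$. A
quantity is {\em negligible} if it is $O(R^{-M})$ for all $M$.
\medskip

For a function $K$ on $N$ put $K^\lambda(x)=\int K(x,u)e^{-iu(\lambda)}du$, and define
$\phi(\partial)K$ by $(\phi(\partial)K)^\lambda=\phi(\lambda)K^\lambda$. Let $K_F$ be the convolution
kernel of $F(L)$ and $h_z$ that of $e^{-zL}$, $\Re z>0$. The map $F\mapsto K_F$ is
continuous between Schwartz spaces \cite{Hu}, so each Schwartz seminorm of $h_{1+it}$
grows polynomially in $t$. Mehler's formula (see \cite[Proposition 4]{MM2}) says that
$h_z^\lambda(x)=H_z(i\lambda,x)$, where
\begin{equation}\label{mehler-f}
H_z(B,x)=(4\pi)^{-n/2}\,{\det}^{1/2}\Bigl(\frac{B}{\sinh zB}\Bigr)
\exp\bigl(-\tfrac14x^\top G(B)x\bigr),\qquad G(b)=b\coth zb .
\end{equation}
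The square root is formed by taking one eigenvalue from each pair $\pm b$. So
$H_z$ is defined and holomorphic for $x\in V_\C$ and for all $B\in\so(V_\C)$ with no
eigenvalue $i\pi p/z$, $0\ne p\in\Z$. It is invariant under $O(V_\C)$ and multiplicative for
orthogonal direct sums. A plane with eigenvalues $\pm b$, $b>0$, contributes the factor
\begin{equation}\label{plane}
\frac{b}{4\pi\sinh\zeta}\exp\bigl(-\tfrac b4\,x^\top x\,\coth\zeta\bigr)
=\sum_{I\geq0}e^{-(2I+1)\zeta}\varphi_I^b(x),\qquad\zeta=zb,
\end{equation}
where the Laguerre functions $\varphi_I^b$ are mutually orthogonal in $L^2(\R^2)$. The
Plancherel formula gives positive measures $\pi_\lambda$ on $[\|\lambda\|,\infty)$ with
\begin{equation}\label{planch}
\|K_F^\lambda\|_2^2=\int|F|^2d\pi_\lambda,\qquad
\int e^{-sE}d\pi_\lambda(E)=h_s^\lambda(0)\le(4\pi s)^{-n/2}\quad(s>0).
\end{equation}

Let $\kappa$ be the infimum of the $a\geq 0$ such that
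$\|\chi(\partial)h_{1+iR}\|_1=O(R^a)$ for every $\chi\in C_c^\infty(\Lambda)$. Put
$$
h_R^*=\sup_{R\le t\le2R}|h_{1+it}|,\qquad \cM(R)=\|h_R^*\|_1,\qquad
\kappa_*=\limsup_{R\to\infty}\frac{\log\cM(R)}{\log R}-1 .
$$

\begin{proposition}\label{reduce}
We have $\kappa_*\le\vs_--\frac12$ and $\kappa_*\le\br\le\vs_+-\frac12\le\kappa$. Neither
$\kappa$ nor $\kappa_*$ increases when $\Lambda$ is replaced by a subspace.
\end{proposition}

\begin{proof}
Let $F$ be supported in $[-1,1]$ and write $e^EF(E)=\int g(t)e^{-itE}dt$. If $\chi=1$ for
$\|\lambda\|\le1$, then by (\ref{planch})
\begin{equation}\label{subord}
K_F=\int g(t)\,\chi(\partial)h_{1+it}\,dt .
\end{equation}
Since $h_{\bar z}=\overline{h_z}$, Cauchy--Schwarz gives $\vs_+\le\kappa+\frac12$. The function
$(1-E)_+^\delta$ is locally in $L^2_s$ for $s<\delta+\frac12$, so $\br\le\vs_+-\frac12$.
\smallskip

Now let $g\in C_c^\infty(\R)$ have $|g|=1$ on $[R,2R]$, and put
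$F_a(E)=e^{-E/2}\widehat g(E-a)$ for $E\geq0$. Then
$F_a(L)h_{1/2}=\int g(t)e^{ita}h_{1+it}\,dt$, so Fourier inversion in $a$ gives
$$
h_R^*\le\int_\R|F_a(L)h_{1/2}|\,da .
$$
Fix $\psi\in C_c^\infty(0,3)$ equal to $1$ on $[1,2]$. First take $g(t)=\psi(t/R)e^{it^2/R}$.
Stationary phase gives $|\widehat g^{(j)}(E)|\lesssim R^{j+1/2}(1+|E|)^{-2}$ for each $j$, so
$\int\|F_a\|_{\infty,s}\,da\lessapprox R^{s+1/2}$. If $s>\vs_-$ it follows that
$\|h_R^*\|_p\lessapprox R^{s+1/2}$ for all $1<p<\infty$. The integral of $h_R^*$ outside a ball of
radius $R^C$ is bounded. Apply H\"older's inequality on that ball and let $p\to1$.
This gives $\kappa_*+1\le s+\frac12$.
\smallskip

Next take $g(t)=\psi(t/R)$, and suppose that $(1-L)_+^\delta$ is bounded on $L^1$. By
dilation, $(r-L)_+^\delta$ has norm $Cr^\delta$. The identity
$\Gamma(\delta+1)e^{-zE}=z^{\delta+1}\int_0^\infty e^{-zr}(r-E)_+^\delta dr$ gives
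$$
\int\|F_a(L)\|_{L^1\to L^1}da\lesssim\int_0^\infty r^\delta e^{-r/2}\int
\Bigl|\int g(t)(\tfrac12+it)^{\delta+1}e^{it(a-r)}dt\Bigr|\,da\,dr\lesssim R^{\delta+1}.
$$
Hence $\kappa_*\le\delta$. Finally, the kernels for $\Lambda'\subset\Lambda$ are the integrals of those for
$\Lambda$ along the fibres of $\Lambda^*\to\Lambda'^*$, which proves the last assertion.
\end{proof}

\section{Analytic Continuation of Mehler's Formula}\label{mehler}

In this section $z=1+iR$ and $B=i\lambda$, where $\lambda$ lies in a fixed bounded subset of
$\so(V)$. All estimates are uniform in $\lambda$. Let $r=\lfloor n/2\rfloor$. Choose an
orthonormal eigenbasis $e_j$ of $V_\C$, indexed by $\pm1,\dots,\pm r$, and also by $0$ if $n$
is odd, with $e_{-j}=\overline{e_j}$. The eigenvalues satisfy $b_{-j}=-b_j$. In this basis
$\so(V_\C)$ is given by $M_{jk}=-M_{-k,-j}$. For $j\neq0$ let $P_j$ be the diagonal matrix with $1$ in
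place $j$, $-1$ in place $-j$, and $0$ elsewhere. Put
$$
\beta_j=|b_j|+\tfrac1R,\qquad\gamma_{jk}=|b_j-b_k|+\tfrac1R,\qquad
\delta_j=\min_{k\ne j}\gamma_{jk},\qquad A=|B|+\tfrac1R .
$$
Note that $\delta_j\le2\beta_j$ for $j\ne0$. Write $\beta^+_{jk}$ and $\beta^-_{jk}$ for the larger and the
smaller of $\beta_j,\beta_k$. We use three weights,
$$
\ell_{jk}=\bigl(\tfrac1R\min\{\beta_j,\beta_k,\gamma_{jk}\}\bigr)^{1/2},\qquad
\ell'_{jk}=\beta^+_{jk}\ell_{jk},\qquad\tau_{jk}=\ell_{jk}/\gamma_{jk},
$$
and for a weight $w$ we put $\|M\|_w=\max|M_{jk}|/w_{jk}$. Each of
$\beta_j,\beta_k,\gamma_{jk}$ is at most the sum of the other two, so their minimum is
comparable to $\gamma_{jk}\beta^-_{jk}/\beta^+_{jk}$. Thus
\begin{equation}\label{sizes}
\tfrac1R\le\ell_{jk}\approx\bigl(\gamma_{jk}\beta^-_{jk}/R\beta^+_{jk}\bigr)^{1/2}
\quad\text{and}\quad\tau_{jk}\lesssim\beta^-_{jk}/\beta^+_{jk}.
\end{equation}

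\begin{lemma}\label{module}
For $w=\ell,\ell',\tau$ we have $\tau_{jk}w_{kl}\lesssim w_{jl}$. Hence
$\|YM\|_w+\|MY\|_w\lesssim\|Y\|_\tau\|M\|_w$.
\end{lemma}

\begin{proof}
We have $\tau_{jk}^2\le1/(R\gamma_{jk})$ and
$\ell_{kl}^2\le\ell_{jl}^2+\gamma_{jk}/R\le2R\gamma_{jk}\ell_{jl}^2$. That proves the case $w=\ell$,
and also the case $w=\ell'$ when $\beta_k\le2\beta^+_{jl}$. If $\beta_k>2\beta^+_{jl}$, then
$\gamma_{jk}\geq\beta_k/2$ and
$\tau_{jk}\ell'_{kl}\le2\ell_{jk}\ell_{kl}\le2(\beta_j\beta_l)^{1/2}/R\le2\ell'_{jl}$. Finally
$\gamma_{jl}\tau_{jk}\tau_{kl}\le\ell_{jk}\tau_{kl}+\tau_{jk}\ell_{kl}\lesssim\ell_{jl}$.
\end{proof}

Call a pair $(j,k)$ {\em far} if $|b_j-b_k|>1/R$. Call a matrix {\em nearly diagonal} if
its far entries vanish. The pairs that are not far generate an equivalence relation,
whose classes we call {\em clusters}. The eigenvalues in a cluster lie in an interval of length
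$n/R$, and a nearly diagonal matrix is block diagonal for the clusters.

\begin{lemma}\label{conj}
Let $w$ be $\ell$ or $\ell'$. Let $D,M\in\so(V_\C)$, with $D$ diagonal, $|D_{jj}|\le c\delta_j$ and
$\|M\|_w\le c$. Then
$$
B+D+M=e^Y(B+D+M')e^{-Y},\qquad|M'_{jk}|+\gamma_{jk}|Y_{jk}|\lesssim\|M\|_w\,w_{jk},
$$
where $Y,M'\in\so(V_\C)$ are holomorphic in $(D,M)$ and $M'$ is nearly diagonal. If $D$ and $M$
are Hermitian, then $Y$ is real and $M'$ is Hermitian.
\end{lemma}

\begin{proof}
The operator ${\rm ad}(B+D)$ multiplies a far entry by a number of size
$\approx\gamma_{jk}$. Given $Z\in\so(V_\C)$, let $M'$ be its nearly diagonal part, and let $Y$ be the
matrix with only far entries such that $[Y,B+D]=Z-M'$. Then
$\|Y\|_\tau\lesssim\|Z\|_w$. By Lemma \ref{module}, the holomorphic map
$Z\mapsto e^Y(B+D+M')e^{-Y}-(B+D)$ equals $Z+O(\|Z\|_w^2)$ in the norm $\|\cdot\|_w$. The
contraction principle inverts it on a ball of fixed radius. If $D$ is Hermitian the map
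preserves Hermitian matrices.
\end{proof}

We will cut $\so(V)$ into balls for the norm
$$
|M|_B=\max\Bigl\{\max_{j\ne k}|M_{jk}|/\ell_{jk},\ \max_j|M_{jj}|/\delta_j\Bigr\}.
$$

\begin{lemma}\label{slow}
Let $\widetilde B\in i\,\so(V)$ with $|\widetilde B-B|_B\le c$. Any eigenbasis of $\widetilde B$ as above can
be labelled so that all the weights, and the norms $|\cdot|_B$, $\|\cdot\|_{\ell'}$ and
$x\mapsto|Ax|$, are comparable to their counterparts for $\widetilde B$. Moreover
$\|\widetilde P_j-P_j\|_{\ell'}\lesssim(\beta_j\delta_j)^{-1}$.
\end{lemma}

\begin{proof}
Adding the diagonal part of $\widetilde B-B$ to $B$ keeps the basis and changes the weights
by bounded factors. So we may assume $\|\widetilde B-B\|_\ell\lesssim c$. By Lemma \ref{conj},
$\widetilde B=e^Y(B+M')e^{-Y}$ with $\|Y\|_\tau\lesssim c$ and $\|M'\|\lesssim c/R$. So the
eigenvalues move by $O(c/R)$ and the weights remain comparable.
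\smallskip

An eigenvector of $B+M'$ with eigenvalue $\widetilde b_k$ involves only those $e_j$ with
$\gamma_{jk}\lesssim1/R$, and for them $\tau_{jk}\approx1$. Therefore the unitary map $U$ with
$Ue_j=\widetilde e_j$ has $\|U^{\pm1}\|_\tau\lesssim1$. By Lemma \ref{module}, conjugation by
$U^{\pm1}$ is bounded for $\|\cdot\|_\ell$ and $\|\cdot\|_{\ell'}$. By (\ref{sizes}),
$\|AU^{\pm1}A^{-1}\|\lesssim1$.
\smallskip

Next, $\widetilde P_j-P_j=[U,P_j]U^{-1}$. The nonzero entries of $[U,P_j]$ are off the diagonal, in
rows or columns $\pm j$, where $\tau\le\ell/\delta_j\le\ell'/(\beta_j\delta_j)$. That proves the last
assertion. It also gives $\|\delta_j(\widetilde P_j-P_j)\|_\ell\lesssim1$. Since
$|\cdot|_B\le\|\cdot\|_\ell$, the norms $|\cdot|_B$ and $|\cdot|_{\widetilde B}$ are comparable.
\end{proof}

\begin{lemma}\label{neardiag}
Let $M\in\so(V_\C)$ be nearly diagonal with $\|M\|_{\ell'}\le c$. Then $H_z$ is holomorphic at
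$B+M$, and $|H_z(B+M,x+\xi)|\le R^Ce^{-c|Ax|^2}$ for $x\in V$ and $\xi\in V_\C$ with
$|\xi|\le c|Ax|$.
\end{lemma}

\begin{proof}
For real bounded $b$ put $S(b)=|b/\sinh zb|$. From $|\sinh zb|^2=\sinh^2b+\sin^2Rb$ and
$\Re\coth\zeta=\sinh(2\,\Re\zeta)/(2|\sinh\zeta|^2)$ we get
\begin{equation}\label{GS}
\Re G(b)\approx S(b)^2,\qquad|G(b)|\lesssim S(b),\qquad|b|+\tfrac1R\lesssim S(b)\lesssim1 .
\end{equation}
Write $S=S(B)$, a real matrix. We claim that
\begin{equation}\label{pert}
\|S^{-1}(G(B+M)-G(B))S^{-1}\|\lesssim\|M\|_{\ell'} .
\end{equation}
Work on one cluster, containing the eigenvalue $b_*$. There all $\beta_j$ are comparable to
one number $\beta$, and $\|M\|\lesssim\|M\|_{\ell'}\beta/R$. Write
$$
G(b)=G_0(b)+\sum_w\frac{w}{z(b-w)},
$$
summed over the boundedly many poles $w=i\pi p/z$, $p\ne0$, within $3n/R$ of $b_*$. Then $G_0$ is
holomorphic and $O(\beta)$ on the disc $|b-b_*|\le2n/R$. So
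$\|G_0(B+M)-G_0(B)\|\lesssim\beta R\|M\|\lesssim\beta^2\|M\|_{\ell'}$, which is enough because
$S\gtrsim\beta$.
\smallskip

Each of these poles has $|w|\approx\beta$. Also $\beta/|z(b_j-w)|\lesssim S(b_j)$. Indeed
$|\sinh zb_j|\lesssim|zb_j-i\pi p|$, which suffices if $|b_j|\geq1/R$, and otherwise
$|zb_j-i\pi p|\geq1$. So $\|(B-w)^{-1}S^{-1}\|\lesssim R/\beta$. In particular
$\|(B-w)^{-1}M\|\lesssim c$, and the Neumann series gives
$$
\bigl\|S^{-1}\tfrac wz\bigl((B+M-w)^{-1}-(B-w)^{-1}\bigr)S^{-1}\bigr\|
\lesssim\tfrac\beta R\bigl(\tfrac R\beta\bigr)^2\|M\|\lesssim\|M\|_{\ell'} .
$$
That proves (\ref{pert}). It also shows that the spectrum of $B+M$ has distance
$\gtrsim R^{-2}$ from the poles, so the determinant in (\ref{mehler-f}) is $O(R^C)$. Since
$|\xi|\lesssim c|Sx|$, (\ref{GS}) and (\ref{pert}) give
$\Re\bigl((x+\xi)^\top G(B+M)(x+\xi)\bigr)\gtrsim|Sx|^2\gtrsim|Ax|^2$.
\end{proof}

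\begin{proposition}\label{strip}
{\rm (i)} If $M\in\so(V_\C)$ and $\|M\|_{\ell'}\le c$, then $H_z$ is holomorphic at $B+M$ and
$|H_z(B+M,x)|\le R^Ce^{-c|Ax|^2}$ for $x\in V$.

{\rm (ii)} Let $j\neq0$ and $\delta_j\geq C/R$. Let $B(s)=B_1+sP_j\in i\,\so(V)$, for $s$ in a real interval on
which $|B(s)-B|_B\le c$. Then, for $x\in V$,
$$
H_z(B(s),x)=\sum_{p\in\Z}f_p(s)e^{ipRs},\qquad
|f_p^{(l)}(s)|\le C_l\,R^C(\beta_j\delta_j)^{-l}e^{-c\beta_j|p|}\quad(l\geq0).
$$
\end{proposition}

\begin{proof}
For (i) apply Lemma \ref{conj} with $w=\ell'$ and $D=0$. By (\ref{sizes}),
$|Y_{jk}|\lesssim c\beta^-_{jk}$, so $e^{-Y}x=x+\xi$ with $|\xi|\lesssim c|Ax|$. Now use the
invariance of $H_z$ and Lemma \ref{neardiag}.
\smallskip

In (ii) we may suppose $b_j>0$. By Lemma \ref{slow} the index $j$ is far from all the
others for each $B(s)$. Let $b_j(s)$ be the corresponding eigenvalue. Define
$\widetilde H(s,\sigma)$ by the formula for $H_z(B(s),x)$, but with
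$\zeta=zb_j(s)-iRs+i\sigma$ in the factor (\ref{plane}) of the $j$th plane. It is $2\pi$--periodic
in $\sigma$, and $\widetilde H(s,Rs)=H_z(B(s),x)$. By Cauchy's estimates it suffices to show, for each
real $s_0$ in the interval, that $\widetilde H$ is holomorphic and $O(R^C)$ for
$|s-s_0|\le c\beta_j\delta_j$ and $|\Im\sigma|\le c\beta_j$.
\smallskip

Use an eigenbasis of $B(s_0)$. By Lemma \ref{slow}, $B(s)=B(s_0)+D+M$ with
$D=(s-s_0)\widetilde P_j$ and $\|M\|_{\ell'}\lesssim c$. Apply Lemma \ref{conj}. Again
$e^{-Y}x=x+\xi$ with $|\xi|\lesssim c|Ax|$. The matrix $M'$ preserves the $j$th plane and its
complement, and on the complement we have (\ref{GS}) and (\ref{pert}). On the plane, the
eigenvalue is
$$
b=b_j(s_0)+(s-s_0)+O(c\beta_j/R)=b_j(s_0)(1+O(c\beta_j)).
$$
The term $iR(s-s_0)$ cancels in $\zeta$, so $\Re\zeta=b_j(s_0)+O(c\beta_j)\approx\beta_j$. Hence
$\Re\coth\zeta\approx\beta_j|\sinh\zeta|^{-2}\gtrsim\beta_j|\coth\zeta|$. It follows that (\ref{GS})
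holds with $b\coth\zeta$ and $\beta_j/|\sinh\zeta|$ in place of $G$ and $S$. We conclude as in
Lemma \ref{neardiag}.
\end{proof}

\section{Upper Bounds for Orthogonal Nilradicals}\label{orth}

We start with the estimate for one piece of a kernel. It holds for any $\Lambda$.

\begin{lemma}\label{box}
Let $\Delta=\{\lambda_0+\sum_1^ms_l\mu_l : |s_l|\le1\}$, where the $\mu_l$ are a basis of $\Lambda$. Let
$\phi\in C_c^\infty(\Delta)$ have bounded derivatives in the coordinates $s_l$. Let $K$ satisfy
$\int_\Delta\|K^\lambda\|_2^2d\lambda\lesssim|\Delta|$. Suppose, for all $\lambda\in\Delta$ and all $l$, that
$s\mapsto K^{\lambda+s\mu_l}(x)$ is holomorphic and bounded by $R^Ce^{-c|A_0x|^2}$ for
$|s|\le c/\Omega_l$, where $A_0\geq1/R$ and $1\lesssim\Omega_l\le R^C$. Then
$$
\|\phi(\partial)K\|_1\lessapprox\bigl(\Omega_1\cdots\Omega_m/\det A_0\bigr)^{1/2}.
$$
If the Fourier transform of $\phi K^\lambda(x)$ in $s_l$ is negligible off a set $\Xi_l$, uniformly
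in the other variables, then $\Omega_l$ may be replaced by $|\Xi_l|$ in this estimate.
\end{lemma}

\begin{proof}
Let $f(s,x)=\phi(\lambda)K^\lambda(x)$. Up to a constant, the left side is the $L^1$ norm of the
Fourier transform $\widehat f(\xi,x)$ in $s$, and $\|\widehat f\|_2\lesssim1$. Cauchy's estimates and
integration by parts give $|\widehat f|\le C_MR^Ce^{-c|A_0x|^2}(1+|\xi_l|/\Omega_l)^{-M}$ for each
$l$ and $M$. So we may restrict to the set where $|A_0x|\le R^\epsilon$ and all
$|\xi_l|\le R^\epsilon\Omega_l$. That set has polynomial volume, so we may also impose any of the conditions
$\xi_l\in\Xi_l$. Now apply Cauchy--Schwarz.
\end{proof}

The Lie algebra of $N_{n,q}$ is $(\R^n)^q+\so(n)^*$, with
$[x,y](\lambda)=\sum_a\langle\lambda x_a,y_a\rangle$. Its dimension is $d=nq+\binom n2$. For even $n$ the
Pfaffian is ${\rm Pf}(\lambda)^q\not\equiv0$, so $N_{n,q}$ has square integrable representations
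\cite{MW}. The group $N_{n,1}$ is the free two-step group. For $\theta\in(0,\infty)^q$ let
$L_\theta=\sum\theta_aL_a$. In coordinates that are orthonormal for $L_\theta$,
\begin{equation}\label{prod}
h_z^\lambda(x_1,\dots,x_q)=\prod_aH_z(i\theta_a\lambda,x_a),\qquad\lambda\in\so(n).
\end{equation}
Arithmetic enters through the counting function
$$
Z(X,R)=\#\{p\in\Z^q : |p|\le X,\ |p\cdot\theta|\le X^2/R\}.
$$

\begin{theorem}\label{orth-upper}
Let $n_j=2n+4-2q-8j$. For $L_\theta$ on $N_{n,q}$ and $\chi\in C_c^\infty(\so(n))$,
$$
\|\chi(\partial)h_{1+iR}\|_1^2\lessapprox R^d\prod_{j=1}^{\lfloor n/2\rfloor}W_j,\qquad
W_j=\sup_{1\le X\le R}\Bigl(\frac RX\Bigr)^{n_j}\min\Bigl\{1,\frac{X^{q+1}}{R\,Z(X,R)}\Bigr\}.
$$
In particular, on $N_{n,1}$ we have $2\kappa\le\binom{n+1}2+\sum_{1\le j\le n/4}(2n+1-8j)$.
\end{theorem}

\begin{proof}
By Lemma \ref{slow} the norms $|\cdot|_B$ are slowly varying. The standard covering argument
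\cite[\S1.4]{Ho} writes $\chi$ as a sum of functions $\phi$, adapted as in Lemma \ref{box} to
boxes $\Delta$ of bounded overlap. Each box is comparable to a small ball for the norm at its
center. Order the eigenvalues at the center so that $b_1\geq\dots\geq b_r\geq0$. The box has an
edge of length $c\ell_{jk}$ for each root of $\so(n)$, that is, for each pair $j\ne\pm k$ modulo
$(j,k)\sim(-k,-j)$. It also has the $r$ edges $-ic\delta_jP_j$.
\smallskip

The weights of $\theta_aB$ are comparable to those of $B$, so Proposition \ref{strip} applies to
each factor of (\ref{prod}) at each point of $\Delta$. Also $\|h^\lambda_{1+iR}\|_2\lesssim1$ by
(\ref{planch}). Thus Lemma \ref{box} applies, with $\det A_0=\prod_k\beta_k^q$, with
$\Omega=1/\beta^+_{jk}$ for a root edge, and with $\Omega_j=R\delta_j/\beta_j\lesssim R$ for a diagonal edge.
\smallskip

Put $X=1/\beta_j$ and $Z=Z(X,R)$. We claim that $\Omega_j$ can also be replaced by $X^{q+1}/Z$. If
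$\delta_j\le C/R$ this is clear, since $Z\lesssim X^q$. Otherwise multiply the $q$ expansions given by
Proposition \ref{strip}(ii). They show that the Fourier transform of $\phi h^\lambda$ along
$P_j$ is negligible unless the frequency is within $R^\epsilon/(\beta_j\delta_j)$ of
$$
\{R\,p\cdot\theta : p\in\Z^q,\ |p|\le R^\epsilon X\}.
$$
Choose vectors $p$ that give a maximal $3X^2$--separated subset of this set. The translates by
those $p$ of the set counted by $Z$ are disjoint. So there are $O(R^{q\epsilon}X^q/Z)$ of them. Since
$X^2\lesssim1/(\beta_j\delta_j)$, the relevant frequencies have measure
$O(R^{(q+1)\epsilon}X^q/(Z\beta_j\delta_j))$. Multiplying by the edge length proves the claim. So
we may replace $\Omega_j$ by $RW_j(R\beta_j)^{-n_j}$; values $c\le X<1$ only affect constants.
\smallskip

To sum over the boxes, divide by $|\Delta|\approx\prod_{\rm roots}\ell_{jk}\prod_j\delta_j$ and integrate in
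$\lambda$. Weyl's integration formula bounds $d\lambda$ by $C\prod_{\rm roots}\gamma_{jk}\,db_1\cdots db_r$. By
(\ref{sizes}), a root contributes
$$
\gamma_{jk}(\beta^+_{jk})^{-1/2}\ell_{jk}^{-1}\approx
R^{1/2}(\beta^+_{jk}/\beta^-_{jk})^{1/2}(\gamma_{jk}/\beta^+_{jk})^{1/2}.
$$
Counting roots gives
$$
\prod_k\beta_k^{-q}\prod_{\rm roots}\beta^+_{jk}/\beta^-_{jk}=R^{nq}\prod_{j=1}^r(R\beta_j)^{n_j}.
$$
Therefore
$$
\|\chi(\partial)h_{1+iR}\|_1\lessapprox\Bigl(R^d\prod_jW_j\Bigr)^{1/2}
\int_{C\geq b_1\geq\dots\geq b_r\geq0}\ \prod_{\rm roots}\Bigl(\frac{\gamma_{jk}}{\beta^+_{jk}}\Bigr)^{1/2}
\prod_{j=1}^r\frac{db_j}{\delta_j}\,.
$$
Put $g_j=\gamma_{j,j+1}$ for $j<r$ and $g_r=\beta_r$. The roots $(j,j+1)$ and $(j+1,j)$ together
contribute $g_j/\beta_j$, and every other root contributes $O(1)$. Also $1/\delta_1\lesssim1/g_1$, and for
$j>1$,
$$
1/\delta_j\lesssim1/\min\{g_{j-1},g_j\}\le\beta_{j-1}/(g_{j-1}g_j).
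$$
So the integrand is $O(1/(g_1\cdots g_r))$ and the integral is $O((\log R)^r)$.
\smallskip

For the last assertion let $q=1$. The $n_j$ are even. If $n_j\le0$ then $W_j\le1$. If
$n_j\geq2$, that is if $j\le n/4$, then $W_j\le R^{n_j-1}$ because $Z\geq1$.
\end{proof}

\section{General Upper Bounds}\label{general}

Now let $\Lambda\subset\so(V)$ be arbitrary. For $\lambda\in\Lambda$ use the notation of Section
\ref{mehler}, and define two Euclidean norms by
$$
|\mu|_{1,\lambda}^2=\sum_{j,l}|\mu_{jl}|^2(\beta_j^{-2}+\beta_l^{-2}),\qquad
|\mu|_{2,\lambda}^2=\sum_{j,l}|\mu_{jl}|^2(\beta_j^2+\beta_l^2)^{-1}.
$$
Let $J_1(\lambda)$ and $J_2(\lambda)$ be the densities of their volume forms on $\Lambda$, and put
$$
\cI(R)=R^{m/2}\int_{\lambda\in\Lambda,\ \|\lambda\|\le3}\bigl(J_1J_2/\det A\bigr)^{1/2}d\lambda .
$$

\begin{theorem}\label{gen-upper}
For every $\Lambda$ we have $\vs_+\le\limsup_{R\to\infty}\log\cI(R)/\log R$.
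\end{theorem}

\begin{proof}
Split (\ref{subord}) dyadically in $t$, with $\chi$ supported in $\|\lambda\|\le2$. It suffices to
prove $\|\chi(\partial)K\|_1\lessapprox\cI(R)$ for $K=\int_R^{2R}g(t)h_{1+it}dt$ with $\|g\|_2=1$.
\smallskip

If $|\mu|_{1,\lambda}\le c$ then $|\mu x|\le c|Ax|$. Since $|Ax|\approx|\lambda x|+|x|/R$, the quadratic
forms $A^2$ at $\lambda$ and $\lambda+\mu$ are comparable. Our two norms are given by the operators
$A^{-2}\otimes1+1\otimes A^{-2}$ and $(A^2\otimes1+1\otimes A^2)^{-1}$, so they too are comparable at
the two points. Cut $\chi$ into pieces adapted to boxes $\Delta$ of bounded overlap, each comparable to a
small ball for $|\cdot|_{1,\lambda_0}$, where $\lambda_0$ is its center. Choose the edges $\mu_l$ orthogonal for
both norms. As $\ell'_{jl}\geq\beta^+_{jl}/R$, Proposition \ref{strip}(i) gives the analytic hypothesis of
Lemma \ref{box} with $\Omega_l=R|\mu_l|_{2,\lambda_0}\gtrsim1$. Here $\prod\Omega_l\approx R^mJ_2/J_1$ and
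$|\Delta|\approx1/J_1$.
\smallskip

For the $L^2$ hypothesis we use $h_z^{s\lambda}(0)=s^{n/2}h^\lambda_{sz}(0)$, (\ref{planch}) and $n\geq3$:
$$
\begin{aligned}
\int_1^2\|K^{s\lambda}\|_2^2\,ds&\lesssim\int\!\!\int_1^2e^{-2E}|\widehat g(sE)|^2ds\,d\pi_\lambda(E)\\
&\lesssim\int E^{-1}e^{-2E}d\pi_\lambda(E)=\int_2^\infty h_s^\lambda(0)\,ds\lesssim1 .
\end{aligned}
$$
Since $|\lambda_0|_{1,\lambda_0}\lesssim1$, the union of the sets $s^{-1}\Delta$, $1\le s\le2$, has measure
$O(|\Delta|)$. Integrating over that union gives $\int_\Delta\|K^\lambda\|_2^2d\lambda\lesssim|\Delta|$. Now
apply Lemma \ref{box} and sum over the boxes.
\end{proof}

For a subspace $\Pi\subset V$ let $\mu_\Pi\in\so(\Pi)$ denote the compression of $\mu$ to $\Pi$.

\begin{definition}
{\rm The space $\Lambda$ is {\em transversal} if, for each $0\ne\lambda\in\Lambda$, compression maps $\Lambda$ onto
$\so(\ker\lambda)$. We say that $k$ {\em occurs} if $k=\dim\ker\lambda$ for some
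$0\ne\lambda\in\Lambda$.}\hfill$\diamondsuit$
\end{definition}

Suppose that $\Lambda$ is transversal, that $\lambda_0\neq0$, and that $\Pi=\ker\lambda_0$ has dimension $k$. For
$\lambda$ near $\lambda_0$, the Schur complement of the $\Pi^\perp$ block is an element of $\so(\Pi)$. Its
singular values are comparable to the $k$ smallest ones of $\lambda$. Its differential at $\lambda_0$ is
compression, so it is a submersion. It follows that $\binom k2\le m-1$, and that
$k-2,k-4,\dots$ also occur. Put
\begin{equation}\label{rho}
\rho_k=\min\bigl\{m-1-\tbinom k2,\ k(n-k)\bigr\}.
\end{equation}

\begin{theorem}\label{trans-upper}
If $\Lambda$ is transversal, then $2\vs_+$ is at most the largest of $n+m$ and the numbers
$m+k+\rho_k$, where $k\geq2$ occurs.
\end{theorem}

\begin{proof}
In this proof list the eigenvalues of $A$ as $\beta_1\geq\dots\geq\beta_n$. They come in equal pairs,
followed by $1/R$ if $n$ is odd. Split the integral $\cI(R)$ into $O((\log R)^n)$ regions, on each of
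which they have fixed dyadic sizes. Let $k_0$ be the largest $k$ that occurs. By compactness of the
unit sphere of $\Lambda$, we have $\beta_{n-k_0}\approx\beta_1$.
\smallskip

Each region has measure $O\bigl(\beta_1^m\prod_{j<l}(\beta_j/\beta_1)\bigr)$. This is clear if
$\beta_1\lesssim1/R$. Otherwise rescale to $\|\lambda\|\approx1$, and cover that shell by finitely many
neighborhoods on which a Schur complement is a submersion. The bound then follows from Weyl's
formula: the set of elements of $\so(k)$ with singular values at most
$\epsilon_1\geq\dots\geq\epsilon_k$ has measure $O(\prod_{j<l}\epsilon_j)$.
\smallskip

The unit vector $\lambda/\|\lambda\|$ has length $O(1/\beta_1)$ in both norms. So $\beta_1J_1$ is at most a
constant times the largest product of $m-1$ of the numbers $1/\beta_l$, indexed by the pairs $j<l$. The
same holds for $\beta_1J_2$ with $1/\beta_j$ in place of $1/\beta_l$.
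\smallskip

Thus the contribution of a region is bounded by a maximum of monomials in the $\beta_j$. Its
logarithm is convex in $(\log\beta_j)$. Up to bounded errors that vector lies in a simplex. At a
vertex of the simplex $\beta_j=1$ for $j\le n-k$ and $\beta_j=1/R$ for $j>n-k$, where either $k$
occurs or $k=n$. For $k=n$ the bound is $R^{(n+m)/2}$. For the other $k$ it is
$$
R^{m/2}\cdot R^{-\binom k2}\cdot\bigl(R^{\binom k2+\rho_k}\cdot R^{\binom k2}\cdot R^k\bigr)^{1/2}
=R^{(m+k+\rho_k)/2}.
$$
If $k\le1$ then $k+\rho_k\le n$. Now apply Theorem \ref{gen-upper}.
\end{proof}

\section{Lower Bounds from Degenerate Forms}\label{lower}

Let $\Pi$ be a Euclidean space of dimension $k$. For $\nu\in\so(\Pi)$ with $\|\nu\|<1$, $y\in\Pi$
and $1\le\tau\le2$, formula (\ref{mehler-f}) gives
\begin{equation}\label{wkb}
H_{1+iR\tau}(i\nu/R,Ry)=R^{-k/2}\cA\,e^{iR\Phi_\tau(\nu,y)},\qquad
\Phi_\tau(\nu,y)=\tfrac14\,y^\top(i\nu)\cot(i\tau\nu)\,y .
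\end{equation}
Here $\Phi_\tau$ is real, and $\cA$ is smooth and nowhere zero as a function of $(\tau,\nu,y,1/R)$, up to
$1/R=0$.
\medskip

The existence of a point where $\Phi_1$ has nondegenerate Hessian is due to Martini and M\"uller
\cite{MM2}, and the concavity of $\Phi_1$ was observed by Li \cite{Li}. We need both, and we include
the short proof.

\begin{lemma}\label{concave}
If $y$ is a cyclic vector for $\nu$, then the Hessian of $\Phi_1$ in $\nu$ is negative definite at
$(\nu,y)$. So $(\nu,y)\mapsto(y,d_\nu\Phi_1)$ is a local diffeomorphism there.
\end{lemma}

\begin{proof}
Let $B=i\nu$ and $Q_p=(B-\pi p)^{-1}$. Then $B\cot B=1+\sum_{p\ne0}(1+\pi pQ_p)$, summed
symmetrically. The second derivative of $\Phi_1$ in a Hermitian direction $M$ is
$\frac12\sum_p\langle\pi pQ_p\,MQ_py,MQ_py\rangle$. Each $\pi pQ_p$ is negative definite, and the vectors
$Q_py$ span $\Pi_\C$.
\end{proof}

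\begin{lemma}\label{twoscale}
Let $\Phi(s)$ and $\Psi(s,s')$ be smooth and real on $\R^j\times\R^l$, with $\Phi''_{ss}$ and
$\Psi''_{s's'}$ nondegenerate at some point. Let $f$ be smooth and supported in a small ball about
that point. If $1\le X\le cR$ and $\xi$ is a real linear function, then
$$
\Bigl|\int f\,e^{i(R\Phi+X\Psi+\xi)}\,ds\,ds'\Bigr|\lesssim R^{-j/2}X^{-l/2}.
$$
This is uniform in $\xi$, for bounded families of $f$, and for small perturbations of $\Phi,\Psi$.
\end{lemma}

\begin{proof}
Write the square of the modulus as an integral over a point and an increment $(h,h')$. The
gradient of the difference of the phases is obtained from $(Rh,Xh')$ by a bounded matrix. Up to
$O(X/R)$ that matrix is block triangular with uniformly invertible diagonal blocks. So the gradient
has size $\approx R|h|+X|h'|$, and the higher derivatives are bounded by the same quantity.
Integration by parts gives $O((1+R|h|+X|h'|)^{-M})$. Now integrate over $(h,h')$.
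\end{proof}

Fix $0\ne\lambda_0\in\Lambda$. Put $\Pi=\ker\lambda_0$, $W=\Pi^\perp$, $k=\dim\Pi\geq2$ and $2r=\dim W$. We
invert $\lambda_0$ on $W$. Choose a decomposition $\Lambda=\Lambda_0\oplus\Lambda_1\oplus\Lambda_2$ with
$$
\Lambda_0=\{\mu\in\Lambda:\mu\Pi=0\},\qquad\Lambda_0+\Lambda_1=\{\mu\in\Lambda:\mu_\Pi=0\}.
$$
For $1\le X\le R^{1/2}$ put $\eta=X/R$ and use the coordinates
$$
\lambda=\mu/X+\nu/R,\qquad x=Ry+Xw .
$$
Here $\mu\in\Lambda_0$ is near $\lambda_0$, the element $\nu=\nu_1+\nu_2\in\Lambda_1+\Lambda_2$ is bounded, $y\in\Pi$ and
$w\in W$. There is a rotation $g$ that carries $\Pi$ onto the invariant subspace belonging to the small
eigenvalues of $\mu+\eta\nu$. We take the one near the identity whose logarithm is off-diagonal for
$W\oplus\Pi$; it is smooth in $(\mu,\eta\nu)$. Write
$$
g^{-1}(\mu+\eta\nu)g=\mu'\oplus\eta\nu',\qquad g^{-1}(y+\eta w)=y'+\eta w' .
$$
The primed quantities are smooth in $(\mu,\nu,y,w,\eta)$ up to $\eta=0$. There $\mu'=\mu$,
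$\nu'=\nu_\Pi$, $y'=y$, and $w'-w$ is linear in $y$. Moreover
\begin{equation}\label{split}
h_z^\lambda(x)=H_z(i\nu'/R,Ry')\,H_z(i\mu'/X,Xw').
\end{equation}

Let $\cT=\{\mu|_\Pi:\mu\in\Lambda_1\}\subset{\rm Hom}(\Pi,W)$. For $v\in\so(\Pi)$ define a symmetric
bilinear form on ${\rm Hom}(\Pi,W)$ by
$$
\cB_v(\alpha,\alpha')=\tr(v\,\alpha^\top\lambda_0^{-1}\alpha').
$$
Its radical is $\{\alpha:\alpha v=0\}$.

\begin{definition}\label{regular}
{\rm The point $\lambda_0$ is {\em regular} if

(a) compression maps $\Lambda$ onto $\so(\Pi)$, and $\dim\cT$ is the number $\rho_k$ of (\ref{rho});

(b) the nonzero eigenvalues of $\lambda_0$ are simple, and its centralizer in $\Lambda_0$ is $\R\lambda_0$;

(c) for some $(y,v)\in\Pi\times\so(\Pi)$, no nonzero $\alpha\in\cT$ has both $\alpha y=0$ and
$\cB_v(\alpha,\cT)=0$.}\hfill$\diamondsuit$
\end{definition}

\begin{theorem}\label{lower-thm}
If $\Lambda$ has a regular point with kernel of dimension $k$, then
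$\cM(R)\gtrapprox R^{(m+k+\rho_k+1)/2}$ for all large $R$. So $2\kappa_*+1\geq m+k+\rho_k$.
\end{theorem}

\begin{proof}
Write $\rho=\rho_k$ and $m_0=\dim\Lambda_0$, so $m=m_0+\rho+\binom k2$. Identify $\Lambda_2$ with
$\so(\Pi)$ by compression. The space $[\Pi,\Pi]$ is the annihilator of $\Lambda_0+\Lambda_1$; identify it with
$\so(\Pi)$ by $v(\mu)=\tr(v\mu_\Pi)$. We construct many disjoint tubes and bound the integral of
$h_R^*$ over each.
\smallskip

{\em The tubes.} By (a), the elements of corank $k$ near $\lambda_0$ form a manifold with tangent space
$\Lambda_0+\Lambda_1$. Choose a submanifold $\Sigma$ of it through $\lambda_0$, with tangent space $\Lambda_1$. For
$\lambda\in\Sigma$ put $\gh_\lambda=\ker\lambda+[\ker\lambda,\ker\lambda]$. Consider the map to $\gn$ from the
total space of this vector bundle.
\smallskip

Move in a direction $\mu\in\Lambda_1$ and put $\alpha=\mu|_\Pi$. To first order $\ker\lambda$ becomes the graph of
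$-\lambda_0^{-1}\alpha$. So modulo $\gh_{\lambda_0}$ the point $(y,v)$ has velocity
$$
\bigl(-\lambda_0^{-1}\alpha y,\ \ \mu_1\mapsto2\cB_v(\alpha,\mu_1|_\Pi)\bigr)\in W+(\Lambda_0+\Lambda_1)^*.
$$
By (c), our map is an immersion on a nonempty Zariski open subset of $\gh_{\lambda_0}$. By Lemma
\ref{concave}, that subset contains a point $p_0=(y_0,-d_\nu\Phi_1(\nu_0,y_0))$ with $y_0$ cyclic for
$\nu_0\in\Lambda_2$. Near $p_0$ the map is bi-Lipschitz. Let $U$ be a small neighborhood of $p_0$ in $\gn$, and
shrink $\Sigma$. For $\lambda\in\Sigma$ put
$$
U_\lambda=\bigl\{(x,u) : (x/R,u/R^2)\text{ lies in $U$ and within $R^{\epsilon-1}$ of }\gh_\lambda\bigr\}.
$$
These tubes are disjoint when the $\lambda$ are $CR^{\epsilon-1}$--separated. That gives
$\gtrsim R^{(1-\epsilon)\rho}$ of them. So it suffices to prove, uniformly in $\lambda\in\Sigma$, that
\begin{equation}\label{tube}
\int_{U_\lambda}h_R^*\gtrsim R^{(k+\binom k2+m_0+1)/2}.
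\end{equation}
The number $\rho$ is the largest value that $\dim\cT$ can have, so $\dim\cT$ is constant on $\Sigma$. Hence
all the data vary smoothly with $\lambda\in\Sigma$, and we write the argument for $\lambda_0$.
\smallskip

{\em The test functions.} For $\mu\in\so(W)$ near $\lambda_0$ let $b_1>\dots>b_r>0$ be the positive
eigenvalues of $i\mu$. Put $I_j=r-j$ and $a_j=2I_j+1$, and let $E(\mu)=\sum_1^r a_jb_j$. Let $\varphi^\mu$ be the
product of the functions $\varphi_{I_j}^{b_j}$ on the invariant planes. With $a_{-j}=-a_j$, second
order perturbation theory gives the Hessian of $E$ as
$$
M\mapsto\frac12\sum_{j\ne l}\frac{a_j-a_l}{b_j-b_l}|M_{jl}|^2 .
$$
All the coefficients are positive. By (b), the hypersurface $\{E=1\}$ of $\Lambda_0$ therefore has
nonzero Gaussian curvature near the ray through $\lambda_0$. (It is a point if $m_0=1$.)
\smallskip

Take $X=1$ and $z=1+it$, with $t=R\tau$ and $1\le\tau\le1+c$. Let $\chi\geq0$ be a bump function with
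small support about $(\lambda_0,\nu_0,y_0)$. Define $T_t$ by
$$
T_t^\lambda(x)=\chi(\mu,\nu,y')\,H_z(i\nu'/R,Ry')\,e^{-zE(\mu')}\varphi^{\mu'}(w').
$$
Let $\cV=R^{-\rho-\binom k2}$, the Jacobian of $(\mu,\nu)\mapsto\lambda$. Apply Plancherel's theorem in $u$,
then (\ref{split}), the orthogonality in (\ref{plane}), and (\ref{wkb}). We get
\begin{equation}\label{pairing}
\int_Nh_{1+it}\overline{T_t}\approx\cV .
\end{equation}

If $|w|>R^{\epsilon/2}$ then $T_t$ is negligible. Elsewhere
$$
T_t(x,u)=R^{-k/2}\cV\int f\,e^{i(R\Phi_\tau(\nu_2,y)+u(\nu)/R)}\,e^{i(u(\mu)-tE(\mu))}\,d\nu\,d\mu,
$$
where $f$ has small support and uniformly bounded derivatives in $(\mu,\nu)$, and vanishes unless $y$ is near $y_0$.
By integration by parts, $T_t$ is negligible unless $u|_{\Lambda_0+\Lambda_1}=O(R^{1+\epsilon/2})$ and
$R^{-2}u|_{\Lambda_2}$ is near $-d_\nu\Phi_1(\nu_0,y_0)$. So it is negligible outside $U_{\lambda_0}$.
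\smallskip

By Lemma \ref{twoscale} with $l=0$, the $\nu$--integral is $R^{-\binom k2/2}$ times a function of $\mu$ with
bounded derivatives. In the $\mu$--integral write $\mu=s\mu_1$ with $E(\mu_1)=1$, so the phase is
$s(u(\mu_1)-t)$. That integral is negligible unless $u|_{\Lambda_0}$ has size $\gtrsim R$ and has a critical point
on $\{E=1\}$ near the support. In that case let $t(u)$ be the critical value. Stationary phase in $\mu_1$,
followed by integration by parts in $s$, bounds the integral by $CR^{-(m_0-1)/2}(1+|t-t(u)|)^{-2}$.
Hence, for all $(x,u)$,
$$
\int|T_t(x,u)|\,dt\lesssim\cV\,R^{-(k+\binom k2+m_0-1)/2}.
$$
Integrate (\ref{pairing}) over $R\le t\le(1+c)R$. As $\|h_{1+it}\|_1\le R^C$, the complement of the tube
contributes a negligible amount, and (\ref{tube}) follows.
\end{proof}

\section{Generic Groups}\label{gen-sec}

Here ``almost every'' refers to the invariant measure on the Grassmannian of $m$--dimensional
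subspaces of $\so(V)$.

\begin{lemma}\label{ae}
Almost every $\Lambda$ is transversal. Let $k=n-2r\geq2$ with $r\geq1$, and suppose that
$m\le\binom n2-r+1$. Then almost every $\Lambda$ in which $k$ occurs has a regular point with kernel of
dimension $k$.
\end{lemma}

\begin{proof}
The pairs $(\lambda_0,\Lambda)$ with $\lambda_0\in\Lambda$ of corank $k$ form a manifold. Its projection to the
Grassmannian is a submersion exactly where compression $\Lambda\to\so(\ker\lambda_0)$ is onto. So Sard's theorem
gives the first assertion. For the second we may assume $m>\binom k2$, and by Fubini's theorem it
suffices to show that almost all pairs are regular.
\smallskip

Fix $\lambda_0$ with simple nonzero eigenvalues, and let $\Lambda/\R\lambda_0$ be a generic subspace of
$\so(V)/\R\lambda_0$. Then \ref{regular}(a) holds by general position. So does (b), because the
centralizer of $\lambda_0$ in $\so(W)$ has dimension $r$ and $(m-1)+(r-1)\le\binom n2-1$.
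\smallskip

Every $\rho_k$--dimensional subspace of ${\rm Hom}(\Pi,W)$ arises as $\cT$, so $\cT$ is generic. Take $v$ of
maximal rank, and take $y$ such that $v\Pi+\R y=\Pi$. The image of a generic $\cT$ in the quotient by the
radical of the symmetric form $\cB_v$ is nondegenerate. So if $\alpha\in\cT$ and $\cB_v(\alpha,\cT)=0$, then
$\alpha v=0$. If also $\alpha y=0$, then $\alpha=0$. That is (c).
\end{proof}

\begin{theorem}\label{generic}
Let $n\geq3$ and $1\le m\le\binom n2$. For all $\Lambda$ outside a proper algebraic subset of the
Grassmannian, $\vs_-=\vs=\vs_+$ is given by {\rm (\ref{main1})}. If the maximum there is attained by one of the
$D_k$, then $\br=\vs-\frac12$.
\end{theorem}

\begin{proof}
Call the three terms in $D_k$, in order, $D_k^1,D_k^2,D_k^3$. Then
$\min\{D_k^1,D_k^2\}=m+k+\rho_k$. Write $k=n-2r$ and $e=\binom n2-m$. We have
$$
D_k^2\le D_k^3\iff e\geq r-1,\qquad D_k^2\le D_k^1\iff e<\tbinom{2r}2 .
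$$
If $e<\binom{2r}2$ then $\Lambda\cap\so(2r)\ne0$, so $k$ occurs provided that $\Lambda$ is transversal.
\smallskip

For the lower bound let $k\geq2$ occur. If $e\geq r-1$, then Lemma \ref{ae} and Theorem \ref{lower-thm}
give $2\kappa_*+1\geq D_k$ for almost all such $\Lambda$. Suppose that $e<r-1$. Almost every subspace $\Lambda'$ of codimension
$r-1$ in $\so(V)$ has $k$ occurring, and so has $2\kappa_*+1\geq D_k^3$ by the case just done. By Fubini's
theorem almost every $\Lambda$ contains such a $\Lambda'$. Proposition \ref{reduce} then gives $2\kappa_*+1\geq D_k$ for $\Lambda$. With
(\ref{known}) and Proposition \ref{reduce}, this proves the lower bounds for $\vs_-$ and $\br$.
\smallskip

The upper bound follows from Theorem \ref{trans-upper} unless $D_k^3<D_k^2$ for some $k\geq2$. In that
case $e\le\lfloor n/2\rfloor-3$. Put $r_*=\lfloor n/4\rfloor$ and $k_*=n-2r_*$. Then
$e\le2r_*-2<\binom{2r_*}2$. So $k_*$ occurs and $D_{k_*}=\min\{D_{k_*}^2,D_{k_*}^3\}$. Now
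\begin{equation}\label{sums}
D_k^2=n+m+\sum_{j=1}^r(2n+2-8j),\qquad D_k^3=\tbinom{n+1}2+1+\sum_{j=1}^r(2n+1-8j),
\end{equation}
and both are largest at $r=r_*$. Theorem \ref{trans-upper} gives $2\vs_+\le D_{k_*}^2$. Theorem
\ref{orth-upper}, with Proposition \ref{reduce} applied to $\Lambda\subset\so(V)$, gives
$2\vs_+\le D_{k_*}^3$.
\smallskip

This proves the theorem for almost every $\Lambda$. The conditions we imposed on $\Lambda$ are semialgebraic,
and a semialgebraic null set lies in a proper algebraic subset.
\end{proof}

For $m=\binom n2$ the Grassmannian is a point and $D_k=D_k^3$. So (\ref{sums}) gives

\begin{corollary}
On the free two-step group with $n\geq4$ generators,
$$
2\vs=2\br+1=\tbinom{n+1}2+1+r_*(2n-3-4r_*),\qquad r_*=\lfloor n/4\rfloor .
$$
\end{corollary}

\begin{corollary}
For $\Lambda$ as in Theorem {\rm \ref{generic}}, $\vs=d/2$ if and only if $m\le2\lceil n/2\rceil$.
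\end{corollary}

\begin{proof}
We have $D_k\le2m$, and $D_k\le2m-1$ when $n$ is odd. That proves sufficiency. Suppose now that
$m>2\lceil n/2\rceil$, so $n\geq4$. Then $D_2>n+m$ for even $n$, and $D_3>n+m$ for odd $n$. We must show that
$2$, respectively $3$, occurs. For a unit vector $x$ the space $\Lambda_x=\{\lambda\in\Lambda:\lambda x=0\}$ has dimension
at least $m-n+1\geq2$. That settles the even case.
\smallskip

Let $n$ be odd, and suppose that every nonzero $\lambda\in\Lambda$ has corank $1$. The Pfaffian of $\lambda$ on its range
orients its kernel. This defines a continuous map from the unit sphere of $\Lambda$ to $S^{n-1}$. The unit
sphere of $\Lambda_x$ is connected, so the image contains exactly one of $\pm x$. The image and its negative
then split $S^{n-1}$ into two disjoint compact sets, which is impossible.
\end{proof}

\section{Arithmetic Sub-Laplacians}\label{arith-sec}

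We return to $L_\theta$ on $N_{n,q}$, now with $n=8$ and $q=4$. Here $d=60$, $n_1=4$, and $n_j<0$ for
$j>1$. So Theorem \ref{orth-upper} gives
\begin{equation}\label{arith-upper}
\|\chi(\partial)h_{1+iR}\|_1\lessapprox R^{63/2}\sup_{1\le X\le R}\bigl(X/Z(X,R)\bigr)^{1/2}.
\end{equation}
The matching lower bound comes from the forms of rank $2$ and norm about $1/X$.

\begin{proposition}\label{arith-lower}
For $1\le X\le R^{1/2}$ we have $\|h_{1+iR}\|_1\gtrapprox R^{63/2}X^{1/2}/Z(X,R)$.
\end{proposition}

\begin{proof}
Let $\lambda_0\in\so(8)$ have rank $2$ and norm $1$, so $\dim W=2$ and $\dim\Pi=6$. Use the coordinates of
Section \ref{lower} in each factor of (\ref{prod}), with $\Lambda_0=\R\lambda_0$, $\Lambda_2=\so(\Pi)$, and $\Lambda_1$ the
off-diagonal matrices. These have dimensions $1$, $15$ and $12$. Write $\mu=b\lambda_0$,
$\mu'=b'\lambda_0$, $\alpha=\nu_1|_\Pi$ and $x_a=Ry_a+Xw_a$. On $\Pi$ the logarithm of $g$ is
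$-\eta\mu^{-1}\alpha+O(\eta^2)$. Expanding,
$$
\begin{aligned}
b'&=b+O(\eta^2),&\nu'&=\nu_2+\eta\,\alpha^\top\mu^{-1}\alpha+O(\eta^2),\\
y_a'&=y_a+O(\eta^2),&w_a'&=w_a+\mu^{-1}\alpha y_a+O(\eta).
\end{aligned}
$$

{\em The phase.} In the $a$th copy of $W$, the factor (\ref{plane}) has
$\zeta=\theta_ab'/X+i\sigma_a$, where
\begin{equation}\label{sigma}
\sigma=\theta b'/\eta\in(\R/2\pi\Z)^4 .
\end{equation}
Fix a multiple $\sigma^0$ of $\theta$ with all coordinates in $(0,\pi/2)$. Put
$\Phi(\nu_2,y)=\sum_a\Phi_1(\theta_a\nu_2,y_a)$ for small $\nu_2$. For $\sigma$ near $\sigma^0$, (\ref{plane}),
(\ref{wkb}) and (\ref{split}) give
$$
h^\lambda_{1+iR}(x)=R^{-12}X^{-4}\cA\,e^{i(R\Phi(\nu_2,y)+X\Psi)}.
$$
Here $\cA\ne0$ and the real function $\Psi$ are smooth in $(b,\nu,\sigma,y,w,\eta,1/X)$, with $\sigma$ regarded as an
independent variable. Let $v\in\so(\Pi)$ represent $d_\nu\Phi(\nu_2,y)$ for the trace form. At $\eta=0$,
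$$
\Psi=b^{-1}\cB_v(\alpha,\alpha)+\frac b4\sum_a\theta_a\,
\bigl|w_a+b^{-1}\lambda_0^{-1}\alpha y_a\bigr|^2\cot\sigma_a .
$$

Fix $w^0$ with all $w^0_a\ne0$. Consider the Hessian determinant of this expression in the $17$ variables
$(\alpha,b,\sigma)$, at $(0,1,\sigma^0)$ and $w=w^0$. It is a polynomial in $(y,v)$. We claim that it is
nonzero for $y=0$ and $v$ invertible. There the Hessian is the direct sum of $2\cB_v$, which is
nondegenerate, and the Hessian of $b\,\psi(\sigma)$, where $\psi=\frac14\sum\theta_a|w_a^0|^2\cot\sigma_a$. The
latter is nondegenerate because $\psi''$ is positive definite and $\psi'\ne0$.
\smallskip

By Lemma \ref{concave}, the map $(\nu_2,y)\mapsto(y,v)$ is a local diffeomorphism on a nonempty open set. So we can
choose $(\nu_0,y^0)$ in that set with $v$ invertible and with the polynomial nonzero. Lemma
\ref{twoscale} applies near this point, with $j=15$ and $l=17$.
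\smallskip

{\em The test function.} Let $\chi(b,\nu,\sigma,y,w)\geq0$ be a bump function with small support, equal to $1$
near $(1,\nu_0,\sigma^0,y^0,w^0)$. Put $T^\lambda=\chi h^\lambda_{1+iR}$, with $\sigma$ given by (\ref{sigma}), and
$\cV=X^{-1}R^{-27}$. The path $s\mapsto s\theta$ in the torus is almost periodic and passes through $\sigma^0$.
So it spends a fixed positive proportion of every long interval in any given neighborhood of $\sigma^0$. As $\eta\to0$, it
follows that
\begin{equation}\label{pairing2}
\int_Nh_{1+iR}\overline T\approx\cV .
\end{equation}

Expand in a Fourier series in $\sigma$, and then substitute (\ref{sigma}). Up to a constant factor,
$$
\begin{gathered}
T(x,u)=R^{-12}X^{-4}\cV\sum_{p\in\Z^4}\int\chi\cA\,e^{i\phi_p}\,d\sigma\,db\,d\nu,\\
\phi_p=R\Phi+X\Psi+p\cdot\theta\,\frac{b'-b}{\eta}-p\cdot\sigma
+\frac bX\bigl(R\,p\cdot\theta+u(\lambda_0)\bigr)+\frac{u(\nu)}R .
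\end{gathered}
$$
By integration by parts in $\sigma$, the sum over $|p|>R^\epsilon X$ is negligible. For the other $p$, the third
term of $\phi_p$ is $X\cdot O(R^\epsilon\eta)$ with all its derivatives, so it amounts to a small perturbation of
$\Psi$. By Lemma \ref{twoscale}, each integral is $O(R^{-15/2}X^{-17/2})$.
\smallskip

By integration by parts in $b$, the integral is negligible unless
$|R\,p\cdot\theta+u(\lambda_0)|\le R^\epsilon X^2$. For fixed $u$, the remaining $p$ can be divided into
$O(R^{5\epsilon})$ classes, in each of which all differences lie in the set counted by $Z(X,R)$. Therefore
\begin{equation}\label{sup}
\|T\|_\infty\lessapprox\cV\,R^{-39/2}X^{-25/2}Z(X,R).
\end{equation}

{\em The tubes.} Regard $u$ as a skew matrix. Integration by parts in $\nu$, with the restrictions just
found, shows that $T$ is negligible outside the following set $U_W$. The $\Pi$ block of $u/R^2$ is
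close to the invertible matrix $-v(\nu_0,y^0)$, and its other blocks are $O(R^\epsilon\eta)$. By (\ref{pairing2}) and
(\ref{sup}),
$$
\int_{U_W}|h_{1+iR}|\gtrapprox R^{39/2}X^{25/2}/Z(X,R).
$$
On $U_W$, the plane belonging to the two smallest singular values of $u$ is within $O(R^\epsilon\eta)$ of $W$. The
Grassmannian of planes in $\R^8$ has dimension $12$. So $U_W$ has $\gtrsim(R^\epsilon\eta)^{-12}$ disjoint images
under $O(8)$. That group preserves $h_{1+iR}$, and the proposition follows.
\end{proof}

We combine this with the factor $N_{4,1}$, which turns the estimate at a fixed time into an estimate
for multipliers.

\begin{theorem}\label{arithmetic}
Let $\theta\in(0,\infty)^4$, and let $L=L_\theta+L'$ on the $70$--dimensional group
$N_{8,4}\times N_{4,1}$. Then
$$
\vs_-(L)=\vs(L)=\vs_+(L)=\br(L)+\frac12=\frac{75}2+\frac1{2(2+\widehat\omega(\theta))}\,.
$$
This number is $75/2$ if the $\theta_a$ are rationally dependent, and $188/5$ for almost every $\theta$. It takes
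every value in between.
\end{theorem}

\begin{proof}
Put $\omega=1/(2+\widehat\omega(\theta))$. The heat kernel of $L$ is the tensor product of those of $L_\theta$ and $L'$.
\smallskip

Let $0<w<\widehat\omega(\theta)$ and $Y=R^{1/(w+2)}$. For large $R$ there is $p\ne0$ with $|p|\le Y$ and
$|p\cdot\theta|\le Y^{-w}=Y^2/R$. If $X\geq Y$, the multiples $jp$ with $|j|\le X/Y$ are counted by $Z(X,R)$.
So $X/Z(X,R)\le Y$ for all $X$. Now (\ref{arith-upper}) gives $2\kappa(L_\theta)\le63+\omega$. Theorem
\ref{orth-upper} gives $2\kappa(L')\le11$. Hence $2\kappa(L)\le74+\omega$.
\smallskip

By Lemma \ref{ae} and Theorem \ref{lower-thm}, with $m=6$, $k=2$ and $\rho_k=4$, we have
$\cM_{L'}(R)\gtrapprox R^{13/2}$ for all large $R$. Integrate over $N_{8,4}$ first. Since $Z(X,t)\le Z(X,R)$ for
$t\geq R$, Proposition \ref{arith-lower} gives, for $1\le X\le R^{1/2}$,
$$
\cM_L(R)\geq\cM_{L'}(R)\inf_{R\le t\le2R}\|h^{L_\theta}_{1+it}\|_1\gtrapprox R^{38}X^{1/2}/Z(X,R).
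$$
If $\widehat\omega(\theta)=\infty$, take $X=1$. Otherwise let $w>\widehat\omega(\theta)$. There are arbitrarily large $X$ for
which no $p\ne0$ has $|p|\le X$ and $|p\cdot\theta|\le X^{-w}$. With $R=X^{w+2}$ this says that $Z(X,R)=1$. In
both cases we obtain $2\kappa_*(L)\geq74+\omega$. The formula follows from (\ref{known}) and Proposition \ref{reduce}.
\smallskip

If the $\theta_a$ are rationally dependent, then $\widehat\omega(\theta)=\infty$. Dirichlet's theorem gives
$\widehat\omega(\theta)\geq3$, and the Borel--Cantelli lemma gives equality almost everywhere. Finally,
$\widehat\omega$ takes every value in $[3,\infty]$; see \cite{Ma}, which rests on \cite{Ro}.
\end{proof}

\end{document}
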